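# Vanishing theorems and syzygies for adjoint bundles in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove vanishing theorems for kernel bundles on a smooth projective variety in positive characteristic. They give effective results on projective normality, higher syzygies and the Koszul property of adjoint bundles. The bounds do not depend on the characteristic, and depend on the variety only through its dimension.

## 1. Introduction

The purpose of this article is to give effective bounds for the syzygies of adjoint bundles in positive characteristic, where Kodaira vanishing is not available.

Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field $k$, with canonical bundle $K$. We write line bundles additively. For a line bundle $L$, put $S=\operatorname{Sym}H^0(L)$ and $R(L)=\bigoplus_{h\ge0}H^0(hL)$. One says that $L$ satisfies $N_p$ if $S\to R(L)$ is onto and $\operatorname{Tor}_i^S(R(L),k)$ is concentrated in degree $i+1$ for $1\le i\le p$. For ample $L$, condition $N_0$ says that $L$ gives a projectively normal embedding, and $N_1$ adds that its ideal is generated by quadrics.

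We first recall what is known over $\mathbf C$.

- For $B$ very ample and $P$ nef, Ein and Lazarsfeld [EL] proved that $K+(n+1+p)B+P$ satisfies $N_p$. Pareschi [Pa] obtained the Koszul property for $p\geq1$.
- Bangere and Lacini [BL] treated the case where $B$ is ample and base point free.
- Mukai's conjecture asks for a similar statement with an arbitrary ample bundle. Caucci and Park [CP] disproved its sharp form. If a multiple of $K$ is allowed, a uniform bound follows from [EL] and Siu's effective very ampleness theorem [Si].

These positive results rest on vanishing theorems which fail in positive characteristic, even for very ample bundles [LR]. There, Smith [Sm] and Keeler [Ke] proved Fujita's freeness and very ampleness statements for ample base point free bundles. For arbitrary ample $A$, Gu, Zhang and Zhang [GZZ] showed that no fixed $m$ makes $K+mA$ base point free on all surfaces. Bounds involving a multiple of $K$ are known for surfaces [DF] and conjectured in general; see [R, Conjecture 1.1]. For syzygies, the general bounds known to us go through Castelnuovo–Mumford regularity and depend on the degree of a given embedding (cf. [BM]).

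Our results, for $k$ of any positive characteristic, are the following.

**Theorem A.** *Let $B$ be very ample, $P$ nef and $p\ge0$. Then*
$$L=(2n-1)\bigl(K+(n+1)B\bigr)+pB+P$$
*satisfies $N_p$. If $p\ge1$, then $R(L)$ is Koszul.*

**Theorem B.** *There is an explicit integer $m(n)$ with the following property. Let $A$ be ample, $P$ nef, $m\ge m(n)$ and $H=2K+mA+P$. Then $H$ is very ample, $dH$ satisfies $N_p$ for $d\ge p+2n$, and $R(dH)$ is Koszul for $d\ge 2n^2+3n-1$.*

Theorem A is the theorem of Ein–Lazarsfeld and Pareschi with an extra factor $2n-1$, which does not depend on $p$. We do not know whether this factor can be removed. In Theorem B a multiple of $K$ is unavoidable by [GZZ], but the constants are not claimed to be sharp.

Our substitute for Kodaira vanishing is to show that a base point free linear system acts as zero on the cohomology in question. For line bundles the system comes from the trace of Frobenius (Section 2). For exterior powers of the conormal bundle it consists of Jacobians (Section 4). Theorem B also needs a uniform lower bound for Seshadri constants, which we obtain in Section 6 by restricting a multiplication map to a curve.

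## 2. A vanishing theorem for line bundles

In this section we prove the vanishing theorem that starts our inductions. Throughout, $k$ has characteristic $\ell>0$, the variety $X$ is smooth, connected and projective of dimension $n\ge1$, and $q=\ell^e$.

The first lemma turns annihilation into vanishing. Arguments of this kind are familiar from Mumford's regularity bounds in [BM].

**Lemma 2.1.** *Let $G$ be a line bundle, $W\subset H^0(G)$ a base point free subspace, $\mathcal E$ a coherent sheaf and $i_0\ge1$. Assume that every $w\in W$ induces the zero map*
$$H^i(\mathcal E((t-1)G))\longrightarrow H^i(\mathcal E(tG))$$
*for all $i\ge i_0$ and $t\ge0$. Then $H^i(\mathcal E(tG))=0$ for $i\ge i_0$ and $t\ge2(n-i)$.*

**Proof.** We use descending induction on $i$, the case $i>n$ being trivial. Consider the exact Koszul complex
$$\cdots\to\textstyle\bigwedge^2W\otimes\mathcal E((t-2)G)\to W\otimes\mathcal E((t-1)G)\to\mathcal E(tG)\to0 .$$
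For $j\ge2$ we have $t-j\ge2(n-i-j+1)$, so $H^{i+j-1}(\mathcal E((t-j)G))=0$ by induction. Hence $W\otimes H^i(\mathcal E((t-1)G))\to H^i(\mathcal E(tG))$ is onto. It is also zero. $\square$

Let $F$ be the absolute Frobenius of $X$. For a line bundle $N$, the trace is a surjection
$$T^e\colon F^e_*\mathcal O_X(K+qN)\longrightarrow\mathcal O_X(K+N),\qquad T^e(f^q\sigma)=fT^e(\sigma).$$
Its images on global sections form a decreasing sequence of subspaces of $H^0(K+N)$. Following Schwede [Sc], we write $S^0(K+N)$ for their common value when $e\gg0$.

For ample $N$, let
$$\varepsilon(N)=\inf_{x\in C}\frac{N\cdot C}{\operatorname{mult}_xC},$$
the infimum running over all integral curves $C\subset X$ and all their points. It is positive by Seshadri's criterion, and at least $1$ if $N$ is very ample. The next two lemmas are due in essence to Mustață–Schwede [MS] and Keeler [Ke], respectively.

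**Lemma 2.2.** *Let $N$ be ample. If $\varepsilon(N)>n$, then $S^0(K+N)$ is base point free. If $\varepsilon(N)>2n$, then $K+N$ is very ample.*

**Proof.** In the first case take $(I,\mathfrak a)=(\mathfrak m_x,\mathfrak m_x^n)$. In the second take $(\mathfrak m_x^2,\mathfrak m_x^{n+1})$ or $(\mathfrak m_x\mathfrak m_y,\mathfrak m_x^n\mathfrak m_y^n)$, with $x\neq y$. In each case $\mathfrak a^q\subset I^{[q]}$.

The pullback of $N$ to the blowup of the point or points, twisted by $\mathfrak a$, is ample by hypothesis. For two points, this class is the average of the pullbacks of ample classes on the two one-point blowups. Serre vanishing on the blowup gives $H^1(X,\mathfrak a^q(K+qN))=0$ for $e\gg0$.

Thus $H^0(K+qN)$ maps onto $\mathcal O_X(K+qN)\otimes\mathcal O_X/I^{[q]}$, which $T^e$ maps onto $\mathcal O_X(K+N)\otimes\mathcal O_X/I$. $\square$

**Lemma 2.3.** *Let $H$ be ample and $W\subset H^0(H)$ base point free. Then*
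$$W\cdot S^0(K+(n+1)H)=S^0(K+(n+2)H).$$

**Proof.** The left side lies in the right side because $wT^e(\sigma)=T^e(w^q\sigma)$.

Let $w_i$ be a basis of $W$. The Koszul complex of the $w_i^q$ is exact. For $e\gg0$ and $2\le j\le n+1$ we have $H^{j-1}(K+q(n+2-j)H)=0$. So every section of $K+q(n+2)H$ has the form $\sum w_i^q\sigma_i$ with $\sigma_i\in H^0(K+q(n+1)H)$. Now apply $T^e$. $\square$

**Proposition 2.4.** *Let $N$ be ample with $\varepsilon(N)>n$, and put $G=K+N$. If $1\le i\le n$ and $D-K-2(n-i)G$ is ample, then $H^i(D)=0$.*

**Proof.** By Lemma 2.2, $W=S^0(G)$ is base point free. In particular $G$ is nef. Given $w\in W$ and any $e$, write $w=T^e(\sigma)$. Then multiplication by $w$ factors as
$$\mathcal O_X\xrightarrow{\ \sigma\ }F^e_*\mathcal O_X(K+qN)\xrightarrow{\ T^e\ }\mathcal O_X(G).$$
Let $D'$ be a line bundle with $D'-K$ ample. Twisting by $D'-G$, we see that $w\colon H^j(D'-G)\to H^j(D')$ factors through $H^j(K+q(D'-K))$. This group vanishes for $j\ge1$ and $e\gg0$. Therefore Lemma 2.1 applies to $\mathcal E=\mathcal O_X(D-2(n-i)G)$. $\square$

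## 3. General lemmas

This section contains two lemmas valid in any characteristic. The first is a form of Cramer's rule.

**Lemma 3.1.** *Let $0\to\mathcal R\to V\otimes\mathcal O_X\to Q\to0$ be an exact sequence of vector bundles, with $Q$ of rank $r$. The image $W$ of $\bigwedge^rV$ in $H^0(\det Q)$ is base point free. For $w\in W$ and $j\geq 0$, the map $w\colon\bigwedge^j\mathcal R\to\bigwedge^j\mathcal R\otimes\det Q$ factors through $\bigwedge^jV\otimes\mathcal O_X$.*

**Proof.** The first assertion is clear. Lift $w$ to $\tilde w\in\bigwedge^rV$ and consider
$$\textstyle\bigwedge^j\mathcal R\to\bigwedge^jV\otimes\mathcal O_X\xrightarrow{\wedge\tilde w}\bigwedge^{j+r}V\otimes\mathcal O_X\to\bigwedge^j\mathcal R\otimes\det Q .$$
The last arrow is the top quotient in the usual filtration of an exterior power. A local splitting of the sequence shows that the composite is multiplication by $w$. $\square$

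For a globally generated vector bundle $E$, the kernel bundle $M_E$ is defined by
$$0\to M_E\to H^0(E)\otimes\mathcal O_X\to E\to0.\tag{3.1.1}$$
In positive characteristic, exterior powers need not be summands of tensor powers. Kempf [K] showed that tensor powers nevertheless control syzygies (see also [Ca]). We include the argument.

**Lemma 3.2.** *Let $L$ be a globally generated line bundle. If $H^1(M_L^{\otimes j}(hL))=0$ for $1\le j\le p+1$ and $h\ge1$, then $L$ satisfies $N_p$.*

**Proof.** Put $V=H^0(L)$ and $U_j=\bigoplus_{h\ge0}H^0(M_L^{\otimes j}(hL))$, so that $U_0=R(L)$. From (3.1.1) we get exact sequences of graded $S$-modules
$$0\to U_{j+1}(-1)\to V\otimes U_j(-1)\to VU_j\to0 .$$
By hypothesis, $U_j/VU_j$ lives in degrees at most $1$ for $j\le p$.

We claim that $\operatorname{Tor}_i(U_j,k)_\delta=0$ whenever $i+j\le p$ and $\delta>i+1$. The case $i=0$ has just been noted. For $i\geq1$, consider
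$$\operatorname{Tor}_i(V\otimes U_j(-1),k)_\delta\to\operatorname{Tor}_i(VU_j,k)_\delta\to\operatorname{Tor}_i(U_j,k)_\delta .$$
The first map is onto, since $\operatorname{Tor}_{i-1}(U_{j+1},k)_{\delta-1}=0$ by induction. The second is onto, since $U_j/VU_j$ is a sum of copies of $k$ and $k(-1)$. The composite is zero, since $V$ annihilates $\operatorname{Tor}(-,k)$. This proves the claim.

As $R(L)_0=k$ and $R(L)_1=V$, the case $j=0$ is $N_p$. $\square$

## 4. Vanishing theorems for kernel bundles

In this section we prove our main vanishing theorem. Fix a very ample bundle $B$ and put
$$V=H^0(B),\qquad J=K+(n+1)B,\qquad L_0=(2n-1)J.$$
Let $\mathcal R$ be the kernel of the surjection from $V\otimes\mathcal O_X$ onto the bundle of $1$-jets of $B$. The jet bundle has determinant $J$, so $J$ is globally generated.

Call a vector bundle $E$ *strongly regular* if
$$H^i(E(P-iB))=0\quad\text{for all }i\ge1\text{ and all nef line bundles }P.$$
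This property is preserved by nef twists. It implies $H^a(E(P-iB))=0$ whenever $a\ge\max(i,1)$. By Mumford's theorem [L, 1.8.5], it also implies that $E$ is globally generated.

**Theorem 4.1.** *If $L-L_0$ is nef, then $L$ is globally generated, and $M_L^{\otimes j}(L_0+jB)$ is strongly regular for every $j\ge0$.*

We reach the theorem through two lemmas and a proposition.

**Lemma 4.2.** *The line bundle $L_0$ is strongly regular.*

**Proof.** We have $\varepsilon((n+1)B)>n$, so Proposition 2.4 applies with $G=J$. For $D=L_0+P-iB$ and $1\le i\le n$, the bundle
$$D-K-2(n-i)J=(2i-2)J+P+(n+1-i)B$$
is ample. $\square$

**Lemma 4.3.** *If $E$ is strongly regular, then so are $E\otimes(\bigwedge^jM_B)(B)$ and $E\otimes(\bigwedge^j\mathcal R)(L_0)$ for all $j\geq0$.*

**Proof.** For the first bundle, tensor the exact complex
$$\textstyle\cdots\to\bigwedge^{j+2}V\otimes\mathcal O_X(-B)\to\bigwedge^{j+1}V\otimes\mathcal O_X\to(\bigwedge^jM_B)(B)\to0$$
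with $E(P-iB)$, and use $H^{i+a}(E(P-(i+a)B))=0$ for $a\ge0$.

For the second, fix $i_0\ge1$ and a nef $P$, and put $\mathcal E=E\otimes(\bigwedge^j\mathcal R)(P-i_0B+J)$. Let $W\subset H^0(J)$ be the base point free space given by Lemma 3.1. For $w\in W$, the map $\mathcal E((t-1)J)\to\mathcal E(tJ)$ factors through
$$\textstyle\bigwedge^jV\otimes E(P+tJ-i_0B).$$
If $t\ge0$, this bundle has no cohomology in degrees $\ge i_0$. Lemma 2.1 with $t=2n-2$ now gives
$$\textstyle H^{i_0}\bigl(E\otimes(\bigwedge^j\mathcal R)(L_0+P-i_0B)\bigr)=0.\qquad\square$$

The next proof uses the Koszul complex of the diagonal, as is classical in the study of syzygies. The complex is not exact, and Lemma 4.3 is what controls its homology.

**Proposition 4.4.** *Assume that $E$, $E'$ and $E\otimes E'(-L_0)$ are strongly regular. Then $E'\otimes M_E(B)$ is strongly regular.*

**Proof.** On $X\times X$, the composite $p_1^*M_B\to V\otimes\mathcal O\to p_2^*B$ gives a map $M_B\boxtimes\mathcal O_X(-B)\to\mathcal O$. Its image is the ideal $I_\Delta$ of the diagonal, because $B$ is very ample. Let $C_\bullet$ be its Koszul complex, so that $C_j=\bigwedge^jM_B\boxtimes\mathcal O_X(-jB)$.

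Near a point of $\Delta$, the bundle $C_1$ has a basis in which $n$ elements map to a regular sequence generating $I_\Delta$ and the others map to zero. Hence the homology sheaves of $C_\bullet$ are the following bundles on $\Delta\cong X$:
$$\mathcal H_j=\textstyle\bigwedge^j\ker\bigl(C_1|_\Delta\to I_\Delta/I_\Delta^2\bigr)=(\bigwedge^j\mathcal R)(-jB).$$

Fix $i\ge1$ and a nef $P$, and put $\mathcal G=E'(B+P-iB)\boxtimes E$. Since $E$ is globally generated and has no higher cohomology, $Rp_{1*}(I_\Delta\otimes p_2^*E)=M_E$. So we must show that $H^i(I_\Delta\otimes\mathcal G)=0$. Splitting $C_\bullet$ into short exact sequences, we see that it suffices to prove
$$H^{i+j-1}(C_j\otimes\mathcal G)=0\quad\text{and}\quad H^{i+j}(\mathcal H_j\otimes\mathcal G)=0\qquad\text{for all }j\ge1 .$$

By the Künneth formula, the first group is
$$\bigoplus_{a+b=i+j-1}H^a\bigl(E'\otimes(\textstyle\bigwedge^jM_B)(B+P-iB)\bigr)\otimes H^b(E(-jB)).$$
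If $a\ge i$, the first factor vanishes by Lemma 4.3. Otherwise $b\ge j$, and the second factor vanishes.

The second group is
$$\textstyle H^{i+j}\bigl(E\otimes E'\otimes(\bigwedge^j\mathcal R)(B+P-(i+j)B)\bigr).$$
It vanishes by Lemma 4.3 applied to $E\otimes E'(-L_0)$. $\square$

**Proof** (of Theorem 4.1). By Lemma 4.2, $L_0$ and $L$ are strongly regular. This gives global generation and the case $j=0$. To pass from $j$ to $j+1$, apply Proposition 4.4 with $E=L$ and $E'=M_L^{\otimes j}(L_0+jB)$. The third hypothesis holds because $E\otimes E'(-L_0)$ is a nef twist of $E'$. $\square$

## 5. Higher syzygies of adjoint bundles

In this section we deduce the two parts of Theorem A. We keep the notation of Section 4.

**Theorem 5.1.** *If $P$ is nef and $p\ge0$, then $L=L_0+pB+P$ satisfies $N_p$.*

**Proof.** Let $1\le j\le p+1$ and $h\ge1$. Then $hL=(L_0+jB)+P'-B$, where
$$P'=(h-1)L+(p+1-j)B+P$$
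is nef. So $H^1(M_L^{\otimes j}(hL))=0$ by Theorem 4.1, and Lemma 3.2 applies. $\square$

For the Koszul property we use the iterated kernel bundles of Lazarsfeld and Pareschi [Pa].

**Theorem 5.2.** *If $L-L_0-B$ is nef, then $R(L)$ is Koszul.*

**Proof.** Put $E_0=L$ and $E_{h+1}=M_{E_h}(L)$. By Lemma 4.2 and Proposition 4.4, applied with $E=E_h$ and $E'=L-B$, every $E_h$ is strongly regular. In particular the definition makes sense, and
$$H^1(M_{E_h}(sL))=H^1(E_{h+1}((s-1)L))=0\quad\text{for }s\ge1 .$$
The modules $\Gamma_h=\bigoplus_{s\ge0}H^0(E_h(sL))$ therefore fit into exact sequences
$$0\to\Gamma_{h+1}(-1)\to H^0(E_h)\otimes R(L)\to\Gamma_h\to0 .$$
Since $\Gamma_0(-1)$ is the irrelevant ideal, these sequences splice to a linear free resolution of $k$ over $R(L)$. $\square$

## 6. Syzygies for arbitrary ample bundles

In this section we remove the very ampleness hypothesis and prove Theorem B. Put
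$$f(n)=\binom{9n^2+28n}{n}^{\binom{10n}{n}},\qquad m(n)=f(n)+2n+3 .$$

The main step shows that a curve whose multiplicity at some point is comparable to its degree lies on a subvariety of $X$ of bounded degree. The degree of the curve itself may be arbitrarily large.

**Proposition 6.1.** *Let $H$ be very ample with $H-K$ nef. Let $C\subset X$ be an integral curve and $x\in C$ a point with $H\cdot C\le 9n\operatorname{mult}_xC$. Then $C$ lies on a subvariety $Y\subseteq X$ with $H^{\dim Y}\cdot Y\le f(n)$.*

**Proof.** Let $\overline V$, $T'$ and $T$ be the restrictions to $C$ of the spaces $V=H^0(H)$, $S^0(K+(n+1)H)$ and $S^0(K+(n+2)H)$, respectively.

A section of a line bundle $D$ whose order at $x$ exceeds $D\cdot C/\operatorname{mult}_xC$ vanishes on $C$. Moreover $(K+(n+2)H)\cdot C\le(n+3)H\cdot C$. Counting jets at $x$ gives
$$\dim\overline V\le\binom{10n}{n},\qquad t:=\dim T\le\binom{9n^2+28n}{n}.$$

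Embed $X$ in the projective space $\mathbf P(V)$ of hyperplanes $W_z\subset V$. The linear span of $C$ is $\Lambda=\mathbf P(\overline V)$. For $z\in\Lambda$, let $\overline W_z\subset\overline V$ be the corresponding hyperplane. By Lemma 2.3 we have $\overline V\cdot T'=T$. Define
$$\Sigma=\{z\in\Lambda\ :\ \overline W_z\otimes T'\to T\text{ is not onto}\}.$$
If $v_i$ is a basis of $\overline V$ and $z_i$ are the coordinates of $z$, then $\overline W_z$ is spanned by the elements $z_iv_j-z_jv_i$. Thus $\Sigma$ is the zero set of the $t\times t$ minors of a matrix of linear forms on $\Lambda$.

We claim that $C\subseteq\Sigma\subseteq X$.

- If $z\in C$, every element of $\overline W_z\cdot T'$ vanishes at $z$. But $T$ is base point free by Lemma 2.2, so $z\in\Sigma$.
- If $z\in\Lambda\setminus X$, then $W_z$ is base point free on $X$. Restricting the equality of Lemma 2.3 to $C$ gives $\overline W_z\cdot T'=T$, so $z\notin\Sigma$.

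Let $Y$ be an irreducible component of $\Sigma$ containing $C$, and let $c$ be its codimension in $\Lambda$. Then $Y$ is a component of the intersection of $c$ general linear combinations of the minors. By Bézout's inequality, $\deg Y\le t^c\le f(n)$. $\square$

**Proposition 6.2.** *Let $A$ be ample, $P$ nef and $m\ge m(n)$. Then $N=K+mA+P$ is ample and $\varepsilon(N)>2n$.*

**Proof.** By Mori's cone theorem [Mo], which holds for smooth projective varieties in every characteristic, $K+(n+1)A$ is nef. So $N-(m-n-1)A$ is nef and $N$ is ample.

Suppose that $\varepsilon=\varepsilon(N)\le2n$. Since $\varepsilon>0$, there is a positive integer $u$ with
$$2n<u\varepsilon\le4n .$$
By Lemma 2.2, $H=K+uN$ is very ample. Both $H-K$ and $2uN-H$ are nef. As $2u\varepsilon<9n$, there are a curve $C$ and a point $x\in C$ with
$$H\cdot C\le2u\,N\cdot C\le9n\operatorname{mult}_xC .$$
Proposition 6.1 gives a subvariety $Y$ of dimension $s\ge1$ with $H^s\cdot Y\le f(n)$.

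On the other hand,
$$H-(m-2n-2)A=\bigl(K+(n+1)A\bigr)+\bigl(uN-(m-n-1)A\bigr)$$
is nef. Hence $H^s\cdot Y\ge(m-2n-2)^s\,A^s\cdot Y>f(n)$, a contradiction. $\square$

It remains to pass to syzygies. We add one kernel bundle at a time, at the cost of one twist each, as Gallego and Purnaprajna do in [GP1, §§3–4] and [GP2, §1].

**Lemma 6.3.** *Let $H$ be very ample and $d\ge1$. If a vector bundle $E$ is $r$-regular with respect to $H$, then $M_{dH}\otimes E$ is $(r+1)$-regular.*

**Proof.** By Mumford's theorem, $E$ is $r'$-regular for all $r'\geq r$, and the maps $H^0(E(r'H))\otimes H^0(H)\to H^0(E((r'+1)H))$ are onto. Composing $d$ of them shows that $H^0(E(rH))\otimes H^0(dH)\to H^0(E((r+d)H))$ is onto. Since $H^1(E(rH))=0$, sequence (3.1.1) gives $H^1(M_{dH}\otimes E(rH))=0$.

For $i\ge2$, the group $H^i(M_{dH}\otimes E((r+1-i)H))$ lies between $H^{i-1}(E((r+1-i+d)H))$ and $H^0(dH)\otimes H^i(E((r+1-i)H))$. Both vanish. $\square$

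**Proof** (of Theorem B). Write $H=K+N$ with $N=K+mA+P$. By Proposition 6.2 and Lemma 2.2, $H$ is very ample.

Proposition 2.4 with $G=H$ gives $H^i(tH)=0$ for $1\le i\le n$ and $t\ge2(n-i)+1$. In particular $\mathcal O_X$ is $2n$-regular. By Lemma 6.3, $M_{dH}^{\otimes j}$ is $(2n+j)$-regular, so
$$H^1(M_{dH}^{\otimes j}(tH))=0\quad\text{for }t\ge2n+j-1 .$$
If $d\ge p+2n$, this covers $t=hd$ for all $h\ge1$ and $j\le p+1$. So $dH$ satisfies $N_p$ by Lemma 3.2.

Finally, take $B=H$ in Theorem 5.2. Since $(n+2)H-J=N$ is ample, $dH-L_0-H$ is nef once $d\ge(2n-1)(n+2)+1=2n^2+3n-1$. $\square$

Taking $P=-2K$, and then $A=K$ and $P=0$, we obtain the following.

**Corollary 6.4.** *Let $m\ge m(n)$ and $d\ge p+2n$. If $-K$ is nef, then $dmA$ satisfies $N_p$ for every ample $A$. If $K$ is ample, then $d(m+2)K$ satisfies $N_p$.*

## References

[BL] P. Bangere and J. Lacini, *Syzygies of adjoint linear series on projective varieties*, Duke Math. J. 174 (2025).

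[BM] D. Bayer and D. Mumford, *What can be computed in algebraic geometry?*, in Computational Algebraic Geometry and Commutative Algebra, Cambridge Univ. Press, 1993.

[Ca] F. Caucci, *The basepoint-freeness threshold and syzygies of abelian varieties*, Algebra Number Theory 14 (2020).

[CP] F. Caucci and J. Park, *Counterexamples to Mukai's conjecture on syzygies of algebraic varieties*, arXiv:2612.39869.

[DF] G. Di Cerbo and A. Fanelli, *Effective Matsusaka's theorem for surfaces in characteristic p*, Algebra Number Theory 9 (2015).

[EL] L. Ein and R. Lazarsfeld, *Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension*, Invent. Math. 111 (1993).

[GP1] F. J. Gallego and B. P. Purnaprajna, *Vanishing theorems and syzygies for K3 surfaces and Fano varieties*, J. Pure Appl. Algebra 146 (2000).

[GP2] F. J. Gallego and B. P. Purnaprajna, *Projective normality and syzygies of algebraic surfaces*, J. Reine Angew. Math. 506 (1999).

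[GZZ] Y. Gu, L. Zhang and Y. Zhang, *Counterexamples to Fujita's conjecture on surfaces in positive characteristic*, Adv. Math. 400 (2022).

[K] G. Kempf, *Projective coordinate rings of abelian varieties*, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

[Ke] D. Keeler, *Fujita's conjecture and Frobenius amplitude*, Amer. J. Math. 130 (2008).

[L] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[LR] N. Lauritzen and A. P. Rao, *Elementary counterexamples to Kodaira vanishing in prime characteristic*, Proc. Indian Acad. Sci. Math. Sci. 107 (1997).

[Mo] S. Mori, *Threefolds whose canonical bundles are not numerically effective*, Ann. of Math. 116 (1982).

[MS] M. Mustață and K. Schwede, *A Frobenius variant of Seshadri constants*, Math. Ann. 358 (2014).

[Pa] G. Pareschi, *Koszul algebras associated to adjunction bundles*, J. Algebra 157 (1993).

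[R] L. Rösler, *On Seshadri constants of adjoint divisors on surfaces and threefolds in arbitrary characteristic*, arXiv:2601.16094.

[Sc] K. Schwede, *A canonical linear system associated to adjoint divisors in characteristic p > 0*, J. Reine Angew. Math. 696 (2014).

[Si] Y.-T. Siu, *Effective very ampleness*, Invent. Math. 124 (1996).

[Sm] K. E. Smith, *Fujita's freeness conjecture in terms of local cohomology*, J. Algebraic Geom. 6 (1997).
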